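\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{rem}{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\centerline{\large\bf On mode locking in dissipative twist maps}
\centerline{\large\bf after the breakdown of invariant curves.}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study area-contracting twist maps of the standard type with an arbitrary Jacobian $0<b<1$. We prove that, for a prevalent nonlinearity and almost every value of the driving parameter, each boundary point of the rotation set is either rational or the rotation number of a smooth attracting invariant curve. In particular, after the breakdown of invariant curves the mode-locking intervals have full measure. This is a two-dimensional counterpart of the theorems of Herman and \'Swi\k{a}tek on circle maps. Neither the Jacobian nor the nonlinearity is assumed small.
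\end{abstract}

\section{Introduction}

A basic route to chaos in dissipative systems starts from an attracting closed invariant curve. While the curve is smooth, the motion on it is quasi-periodic or synchronized, and the parameter values of each synchronized regime fill an Arnold tongue. As the nonlinearity grows, the tongues overlap and the curve is destroyed. The ways in which this happens inside one tongue were described by Afraimovich and Shilnikov \cite{AS}, see also \cite{ACHM}. Gonchenko, Gordeeva, Lukjanov and Ovsyannikov \cite{GGLO} analysed the point on the boundary of a tongue at which the saddle-node acquires a homoclinic tangency. These results concern a single tongue, whereas there is one for every rational number. The global question about the transition from synchronization to chaos is how much room all the tongues together leave for anything else.

For circle maps the answer consists of two classical results. In families of diffeomorphisms, smooth quasi-periodic motions occupy a set of parameters of positive measure and account for almost all parameters with an irrational rotation number \cite{He,Ts}. For maps with critical points, Jensen, Bak and Bohr \cite{JBB} found numerically that the mode-locking intervals have full measure, i.e.\ the ``devil's staircase'' is complete. \'Swi\k{a}tek proved this for critical homeomorphisms \cite{Sw88} and for the end points of the rotation interval of non-invertible maps \cite{Sw89}, see also \cite{Ve}. The same picture was observed numerically in the two-dimensional dissipative standard map \cite{BBJ}.

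In dimension two, the topological theory of rotation sets and tongues of twist maps is well developed \cite{LC,An,Cr}, and smooth invariant curves are supplied by KAM theory \cite{CCL}. Gaidashev and Yampolsky \cite{GY} constructed critical invariant curves for small perturbations of one-dimensional maps. For recent work on the persistence and destruction of invariant graphs see \cite{KMW,ZZ}, and for the related completeness conjecture of Aubry in the area-preserving case see \cite{SX}. We do not know of a version of \'Swi\k{a}tek's theorem for dissipative diffeomorphisms, even with a small Jacobian. The difficulty is that the role of critical points is now played by tangencies, whose number, position and order are not known in advance. Even Denjoy's theorem fails for attracting curves of $C^\infty$ annulus diffeomorphisms \cite{Ha}.

The main result of this paper, Theorem~\ref{thm:main}, establishes the one-dimensional picture for typical maps of the standard type with any Jacobian $0<b<1$. The proof studies the ordered invariant set at an end point of an irrational tongue. We show that typically its tangencies are quadratic and well separated in time. Since the parameter is extremal, they all bend in the same direction. This gives a one-sided distortion estimate, which replaces the cross-ratio inequalities of the one-dimensional theory. If the set is not a closed curve, the estimate forces the rotation number to have an infinite upper derivative with respect to the parameter. A monotone function can do this only on a null set.

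Several tools are borrowed. Sub- and supersolutions are used as in Angenent \cite{An}. Our record times are Pliss times, and the long intervals between them are finite-time versions of the critical points of \cite{CP}. Lemma~\ref{lem:typ} perturbs the map along a piece of orbit in the spirit of \cite{KH}, and it is modelled on the Minami and fractional moment estimates for random operators \cite{Mi,AM}. The first step in Section~\ref{sec:proof} adapts the Denjoy--Schwartz argument.

\section{Statement of the problem and main results}

Fix $0<b<1$, an integer $r\ge3$ and a function $g\in C^r(\T)$, $\T=\R/\mathbb Z$. Consider the family of diffeomorphisms $f_\omega$ of the cylinder $\T\times\R$:
\begin{equation}\label{eq:map}
\bar y=by+\omega+g(x),\qquad \bar x=x+\bar y .
\end{equation}
The Jacobian equals $b$. For $g=\frac{k}{2\pi}\sin2\pi x$ this is the dissipative standard map. We identify a lifted orbit with the sequence of its $x$-coordinates. Then the orbits are the solutions of $E(x)_j=\omega$, where
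$$
E(x)_j=x_{j+1}+bx_{j-1}-G(x_j),\qquad G(x)=(1+b)x+g(x).
$$
A sequence has {\em rotation number} $\alpha$ if $\sup_j|x_j-j\alpha|<\infty$. The {\em rotation set} $R(\omega)$ is the set of rotation numbers of orbits of $f_\omega$. The {\em tongue} of $\alpha\in\R$ is $T_\alpha=\{\omega:\alpha\in R(\omega)\}$.

The first theorem describes the bifurcation diagram and holds for every $g$. It is essentially known \cite{An,Cr}. We prove it because its proof introduces the objects needed later.

\begin{thm}\label{thm:diag}
Every tongue is a non-empty segment $T_\alpha=[\omega_-(\alpha),\omega_+(\alpha)]$. The set $R(\omega)$ is non-empty and compact, and the functions $\rho_-(\omega)=\min R(\omega)$ and $\rho_+(\omega)=\max R(\omega)$ are non-decreasing. If $\alpha$ is irrational and $\omega_-(\alpha)<\omega<\omega_+(\alpha)$, then $\alpha$ is an interior point of $R(\omega)$.
\end{thm}

By a {\em quasi-periodic attractor} we mean an invariant $C^r$-smooth graph over $\T$ which is normally hyperbolic and attracting, and on which $f_\omega$ is topologically conjugate to an irrational rotation. A property of $g$ is {\em prevalent} \cite{HSY} if there is a random function $\tilde g\in C^r(\T)$ such that, for {\em every} $g_0\in C^r(\T)$, the function $g=g_0+\tilde g$ has this property almost surely. We use
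\begin{equation}\label{eq:random}
\tilde g(x)=\sum_{n\ge0}(1+n)^{-r-2}\,(\zeta_n\cos2\pi nx+\zeta_n'\sin2\pi nx),
\end{equation}
where $\zeta_n,\zeta_n'$ are independent centred Gaussian variables with the same positive variance, which may be arbitrarily small.

\begin{thm}\label{thm:main}
Let $0<b<1$ and $r\ge3$. For a prevalent $g\in C^r(\T)$ the following statements hold.

1$)$ For almost every $\omega$, if $\omega$ is an end point of a tongue $T_\alpha$ with irrational $\alpha$, then $\alpha$ is Diophantine and $f_\omega$ has a quasi-periodic attractor with rotation number $\alpha$.

2$)$ For almost every $\omega$, each boundary point of $R(\omega)$ is either rational or the rotation number of a quasi-periodic attractor.

3$)$ In any interval of $\omega$ without quasi-periodic attractors, the functions $\rho_\pm$ are rational and locally constant on an open set of full measure. If $\min g'\le-1-b$, this applies to the whole $\omega$-axis.
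\end{thm}

\begin{rem}
The theorem applies to almost every small perturbation of the dissipative standard family, for all $b$ and $k$. It does not decide the question for an individual function such as the pure sine. Typicality is used only to verify the two non-degeneracy conditions {\bf A} and {\bf B} of Section~\ref{sec:first}.
\end{rem}

\section{Properties of ordered orbits}\label{sec:ord}

Put $K=\max|G'|$. The letters $c,C$ denote positive constants.

A sequence $y$ is a {\em subsolution} for $\omega$ if its {\em defect} $e=E(y)-\omega$ is everywhere non-positive, and a {\em supersolution} if $e\ge0$. Since $E(y)_j$ increases with $y_{j\pm1}$, a finite-valued infimum of subsolutions is a subsolution. For the same reason, if two subsolutions satisfy $y_i\le y_i'$ and $y_{i+1}\ge y'_{i+1}$, then the sequence that follows $y$ up to time $i$ and $y'$ afterwards is a subsolution.

The map $\Psi_\omega(y)=y+(E(y)-\omega)/2K$ preserves the order of sequences. It transforms a defect $e\le0$ into a defect $e'$ with
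\begin{equation}\label{eq:defect}
e'_j\le \tfrac12e_j+\tfrac1{2K}(e_{j+1}+be_{j-1}).
\end{equation}

Let $\omega_-(\alpha)$ be the infimum of those $\omega$ which admit a subsolution with rotation number $\alpha$. Let $\omega_+(\alpha)$ be the supremum of those which admit a supersolution with rotation number $\alpha$. By averaging over $j$, and by testing with $y_j=j\alpha$, we get $|\omega_\pm(\alpha)-(1-b)\alpha|\le\max|g|$. The change $x\to-x$ interchanges the two problems and preserves the law of (\ref{eq:random}), so we mostly consider $\omega_-$.

Given a subsolution $y$ with rotation number $\alpha$, put
$$
u(\theta)=\inf\{y_j+m:\ j,m\in\mathbb Z,\ j\alpha+m\ge\theta\}.
$$
This function is non-decreasing, and $u(\theta+1)=u(\theta)+1$. Every sequence $u(\theta+j\alpha)$ is a subsolution that deviates from $u(\theta)+j\alpha$ by at most $1$. Taking limits of such sequences, we see that the infimum defining $\omega_-(\alpha)$ is attained and that $\omega_-$ is lower semicontinuous.

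Now let $\alpha$ be irrational and $\omega=\omega_-(\alpha)$. Then
\begin{equation}\label{eq:noslack}
\begin{array}{c}\mbox{\em no subsolution with rotation number $\alpha$ has defect $\le-\eta<0$}\\
\mbox{\em on a set of times with bounded gaps.}\end{array}
\end{equation}
Indeed, by (\ref{eq:defect}), finitely many iterations of $\Psi_\omega$ would make the defect uniformly negative, and $\omega$ could be lowered. Take the function $u$ for this $\omega$ and make it left-continuous. A negative defect at one value of $\theta$ would persist on an interval of $\theta$, contrary to (\ref{eq:noslack}). Hence all the sequences $u(\theta+j\alpha)$ and $u(\theta+j\alpha+0)$ are orbits. We call $\theta$ their {\em phase} and denote the set of these orbits by $\Lambda$. It is totally ordered, and it projects to a compact minimal set of $f_\omega$ whose only invariant measure is $d\theta$.

The difference $d=z-x$ of two orbits solves
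\begin{equation}\label{eq:lin}
d_{j+1}+bd_{j-1}=\tilde a_jd_j,
\end{equation}
where $\tilde a_j$ is a value of $G'$ between $x_j$ and $z_j$. For distinct orbits $x\le z$ of $\Lambda$ it follows that $d_j>0$ for all $j$, and
\begin{equation}\label{eq:ratio}
b/K\le d_{j+1}/d_j\le K .
\end{equation}
In particular, $u$ is strictly increasing.

\begin{lem}\label{lem:min}
Let $z\in\Lambda$, and let $y\ne z$ differ from $z$ at finitely many times. If $y\le z$, then $y$ is not a subsolution. If $y\ge z$ and $u$ is continuous, then $y$ is not a supersolution.
\end{lem}

{\bf Proof.} Let $y\le z$ be a subsolution, and let $[m,n]$ be the smallest interval outside which $y=z$. The defect is negative at $m-1$ and $n+1$. By (\ref{eq:defect}), for large $i$ the sequence $\Psi_\omega^i(y)$ has negative defect on all of $[m-i-1,n+i+1]$, and it equals $z$ outside $[m-i,n+i]$. So the same finite correction produces a negative defect on every piece of $z$ that is close enough, modulo~$1$, to this piece. By minimality such pieces occur with bounded gaps. Correcting a well-spaced family of them contradicts (\ref{eq:noslack}).

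Let $y\ge z$ be a supersolution and $u$ be continuous. The lowest orbit $z'\in\Lambda$ with $z'\ge y$ touches $y$ at some time. Comparing the defects there shows that $z'$ touches $y$ at both neighbouring times, hence at all times. This is impossible, since $z'>z$. The lemma is proved.

\begin{lem}\label{lem:loops}
Let $\alpha$ be irrational, $\omega=\omega_-(\alpha)$ and $\delta>0$.

1$)$ We have $\omega_-\le\omega$ on a left neighbourhood of $\alpha$, and $\omega_-\le\omega+\delta$ on a right neighbourhood.

2$)$ Let $t=p-q\alpha>0$, $q\ge3$. Suppose that a subsolution for $\omega+\delta$ equals $u(\theta+j\alpha)$ for $j\le1$ and $u(\theta+t+j\alpha)$ for $j\ge q-1$. Then $\omega_-\le\omega+\delta$ on $[\alpha,p/q]$. Such a subsolution exists if $u(\varphi+t)-u(\varphi)\le\delta$ for some $\varphi$.

3$)$ If $p/q<\alpha<(p+\delta)/q$, then $\omega_-\le\omega+\delta$ on $[\alpha,(p+\delta)/q]$.
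\end{lem}

{\bf Proof.} We use two observations. First, if two periodic (modulo $1$) subsolutions have a common pair of consecutive terms, their periods can be concatenated in any order. This gives subsolutions with all intermediate rotation numbers. Second, if $\varphi_{j+1}\ge\varphi_j+\alpha$ for all $j$, then
\begin{equation}\label{eq:slip}
E(y)_j\le\omega+u(\varphi_{j+1})-u(\varphi_j+\alpha)\qquad\mbox{for } y_j=u(\varphi_j).
\end{equation}

Fix $\theta$, and let $m-n\alpha>0$ be small. Extend the terms $u(\theta+j\alpha)$, $0\le j<n$, by the rule $y_{j+n}=y_j+m$. By (\ref{eq:slip}) and the left continuity of $u$, this is a subsolution for $\omega+\delta$. All these subsolutions contain the pair $u(\theta),u(\theta+\alpha)$, and their rotation numbers $m/n$ decrease to $\alpha$ along a subsequence. This proves the second half of 1). In the situation of 2), the terms with $0\le j<q$ extend in the same way to a subsolution with rotation number $p/q$ containing the same pair. The last claim of 2) follows from (\ref{eq:slip}) with a single jump of the phase, made at time $2$.

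To prove 3), let $\alpha<\alpha'\le(p+\delta)/q$. Advance the phase by $\alpha$ at each step. At time $iq$, let $X_i=u(\varphi)$ be the value reached. If $X_i<iq\alpha'$, increase the phase to $\max\{\varphi':u(\varphi')\le X_i+\delta\}$. Since $q\alpha>p$, we then have $X_{i+1}\ge X_i+p+\delta\ge X_i+q\alpha'$. Otherwise make no jump. By (\ref{eq:slip}) we obtain a subsolution for $\omega+\delta$ on $j\ge0$, and it stays within a bounded distance of $j\alpha'$. A limit of its translates is defined for all $j$.

It remains to prove the first half of 1). The Lyapunov exponents of $\Lambda$ have sum $\log b<0$. By Pesin's stable manifold theorem \cite{BP}, almost every point of $\Lambda$ lies in a $C^1$ stable manifold of positive dimension. So there are a continuity point $\theta$ of $u$ and an orbit $y$ such that $y_0>u(\theta)$ and $y_j-u(\theta+j\alpha)\to0$ as $j\to+\infty$. Choose $t>0$ with $u(\theta+t)<y_0$, and then $j_0>0$ with $y_{j_0}<u(\theta+j_0\alpha+t/2)$.

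Let $n$ be large and $n\alpha-m\in(t/2,t)$. The orbit $y'_j=y_{j+n}-m$ satisfies $y_0'<y_0$ and $y'_{j_0}>y_{j_0}$. Hence we can switch from $y'$ to $y$ between some times $i$ and $i+1$, $0\le i<j_0$. This means that $y_{i+1},\dots,y_{i+n}$ is the period of a subsolution for $\omega$ with rotation number $m/n<\alpha$. All these subsolutions contain the pair $y_{j_0},y_{j_0+1}$, and $m/n\to\alpha$. The lemma is proved.

\subsection{Proof of Theorem~\ref{thm:diag}}

Clearly $T_\alpha\subset[\omega_-(\alpha),\omega_+(\alpha)]$. For $\omega$ in this segment, take a subsolution $y$ and a supersolution $y'$ with rotation number $\alpha$. After an integer translation, $y'\le y$. Then $\Psi_\omega^n(y)$ decreases to an orbit lying between them, so $\omega\in T_\alpha$.

For irrational $\alpha$ we have found orbits at $\omega=\omega_-(\alpha)$, so $\omega_-(\alpha)\le\omega_+(\alpha)$. By semicontinuity this holds for all $\alpha$. Thus the closed sets $\{\alpha:\omega_-(\alpha)\le\omega\}$ and $\{\alpha:\omega_+(\alpha)\ge\omega\}$ cover $\R$, and $R(\omega)$ is their intersection. The first is bounded above and the second is bounded below. Hence $\rho_+$ is the maximum of the first set and $\rho_-$ is the minimum of the second, and both are non-decreasing. The last claim of the theorem follows from Lemma~\ref{lem:loops}(1) and its analogue for $\omega_+$.

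\subsection{A priori estimates}

Given numbers $a_j$, define for intervals of integers
$$
D(\emptyset)=1,\quad D[m,m]=a_m,\quad D[m,n]=a_nD[m,n-1]-bD[m,n-2].
$$
These are tridiagonal determinants. Along an orbit $z$ we take $a_j=G'(z_j)$, and we write $\tilde D$ for the determinants of another sequence $\tilde a_j$. The entries of the product of the matrices $\left(\begin{smallmatrix}0&1\\-b&a_j\end{smallmatrix}\right)$, $m\le j\le n$, which is the derivative of the iterated map, are $D[m,n]$, $D[m,n-1]$, $-bD[m+1,n]$ and $-bD[m+1,n-1]$. We need two elementary identities. The first is
\begin{equation}\label{eq:tele}
\tilde D[m,n]-D[m,n]=\sum_{j=m}^n(\tilde a_j-a_j)\,\tilde D[m,j-1]\,D[j+1,n].
\end{equation}
The second says that a solution of $v_{j+1}+bv_{j-1}=a_jv_j$, $m\le j\le n$, satisfies
\begin{equation}\label{eq:dir}
D[m,n]\,v_j=D[m,j-1]\,v_{n+1}+b^{j-m+1}D[j+1,n]\,v_{m-1}.
\end{equation}

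Suppose that this equation has a positive solution on $\mathbb Z$ and that $|a_j|\le K$. By induction, all $D(I)$ are then positive, and adding a site at either end of $I$ multiplies $D(I)$ by a factor in $[b/K,K]$. This applies to (\ref{eq:lin}) for two orbits of $\Lambda$. It also applies along each orbit of $\Lambda$, since a limit of normalized differences is a positive solution.

\begin{lem}\label{lem:apriori}
For almost every $\omega$, whenever $\omega=\omega_-(\alpha)$ with irrational $\alpha$, the following hold.

1$)$ If $\delta$ is small and $\omega_-\le\omega+\delta$ on $[\alpha,\alpha']$, then $\alpha'-\alpha\le C\delta$.

2$)$ $|q\alpha-p|\ge cq^{-3}$ for all integers $p$ and $q\ge1$.

3$)$ $u(\theta+t)-u(\theta)\ge t^{20}$ for all $\theta$ and all small $t>0$.

4$)$ For each $\varepsilon>0$ there are $C_\varepsilon,\eta>0$ with the following property. If $z\in\Lambda$ and $|\tilde a_j-G'(z_j)|\le\eta$ on an interval $I$, then $|\tilde D(I)|\le C_\varepsilon e^{\varepsilon|I|}$. Moreover, $\int_0^1\log D[1,n]\,d\theta\ge-C$ for all $n$.
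\end{lem}

{\bf Proof.} For rational $s$ put $\rho_s(\omega)=\inf\{\alpha'\ge s:\omega_-(\alpha')>\omega\}$. This is a finite non-decreasing function. Discard the null set of $\omega$ at which some $\rho_s$ has no finite derivative. Discard also the countable set of values of $\omega_-$ at its local maxima. For a remaining $\omega=\omega_-(\alpha)$, Lemma~\ref{lem:loops}(1) gives $s<\alpha$ with $\rho_s(\omega)=\alpha$. Now 1) follows from the differentiability of $\rho_s$.

Fix $s$, and consider those $\omega$ for which $\rho_s(\omega)=\alpha\in(p/q-q^{-4},p/q)$. The mean of $u(\varphi+t)-u(\varphi)$ is $t$, so Lemma~\ref{lem:loops}(2) gives $\rho_s(\omega+q^{-3})\ge p/q$. Hence these $\omega$ form a set of diameter at most $q^{-3}$. By Lemma~\ref{lem:loops}(3) the same is true for the interval $(p/q,p/q+q^{-4})$. For bounded $\omega$ only $O(q)$ values of $p$ occur. Thus the Borel--Cantelli lemma gives 2).

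Let $p_n/q_n>\alpha$ be a convergent with $n$ large, and put $t_n=p_n-q_n\alpha$. By 1) and Lemma~\ref{lem:loops}(2),
$$
u(\varphi+t_n)-u(\varphi)\ge ct_n/q_n\ge cq_{n+1}^{-2}\qquad\mbox{for all }\varphi.
$$
Given a small $t$, choose such an $n$ with $t_n\le t<t_{n-2}$. By 2), $q_{n+1}\le Cq_{n-1}^9\le Ct^{-9}$. This gives 3).

Let $\kappa$ be the top Lyapunov exponent of $\Lambda$. The norm of the matrix product along $\Lambda$ is comparable with $D[1,n]$, so $\int\log D[1,n]\,d\theta\ge\kappa n-C$ by subadditivity. For a continuous cocycle over a uniquely ergodic system, $\frac1n\log$ of the norm is at most $\kappa+o(1)$ uniformly \cite{Fu}. Splitting $I$ into long pieces of fixed length, we obtain the first bound in 4) with $\kappa+\varepsilon$ in place of $\varepsilon$. It remains to show that $\kappa=0$.

Suppose not. Take $\varepsilon=|\kappa|/200$, $n$ large and $t=e^{-5\varepsilon n}$, and put $d_j=u(\theta+t+j\alpha)-u(\theta+j\alpha)$. For most $\theta$ we have $d_j\le n^2t$ for $|j|\le n+1$, and $D[-n,n]\ge e^{(2\kappa-\varepsilon)n}$. If $\kappa<0$, then $d_{n+1}\le\tilde D[0,n]d_0\le Ce^{(\kappa+\varepsilon)n}$. If $\kappa>0$, then (\ref{eq:tele}) gives $\tilde D[-n,n]\ge\frac12D[-n,n]$, and (\ref{eq:dir}) gives $d_0\le Ce^{-(\kappa-2\varepsilon)n}$. Both bounds contradict $d_j\ge t^{20}=e^{-100\varepsilon n}$. The lemma is proved.

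\medskip
We shall use 4) also in the following form. An orbit at distance $h$ from an orbit of $\Lambda$ is at distance at most $he^{o(n)}$ after $i\le n$ forward steps, and at most $hb^{-i}e^{o(n)}$ after $i\le n$ backward steps. This holds as long as these bounds tend to zero as $n\to\infty$.

\section{Tangencies on $\Lambda$ and the description of mode locking}\label{sec:first}

For $z\in\Lambda$ and a large integer $J$ put $W=[-J,3J]$. For $j\in W$ define
$$
\chi_j=\frac{D[-J,j-1]}{D[-J,-1]}\quad(j\le0),\qquad
\chi_j=b^j\,\frac{D[j+1,3J]}{D[1,3J]}\quad(j\ge0).
$$
This sequence solves the linearized equation on $W\setminus\{0\}$ with $\chi_0=1$ and with zero values at $-J-1$ and $3J+1$. Put
$$
\Delta=a_0-\chi_1-b\chi_{-1}=\frac{D(W)}{D[-J,-1]\,D[1,3J]}>0,\qquad
M=\sum_{j\in W}b^{-j}\chi_j^3\,G''(z_j).
$$
A small $\Delta$ means that the direction coming from the past is almost tangent to the direction contracted in the future. The number $M$ is the quadratic coefficient of this tangency. We impose the following conditions, for every sufficiently small $\delta>0$, all sufficiently large $J$ (depending on $\delta$) and all $z\in\Lambda$.

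\medskip
{\bf A.} There are no disjoint intervals $I,I'\subset W$ with $D(I),D(I')\le e^{-\delta J}$.

{\bf B.} If $D[-J,-1]$ and $D[1,3J]$ are at least $e^{-\delta J/100}$, then $\max(\Delta,|M|)\ge e^{-\delta J}$.

\begin{lem}\label{lem:typ}
For a prevalent $g$ and almost every $\omega$, every set $\Lambda$ with the properties of Lemma~\ref{lem:apriori} satisfies {\bf A} and {\bf B}.
\end{lem}

Put $\beta=b^{1/10}$. Let $x<z$ be orbits of $\Lambda$ whose phases differ by a small $t>0$, and let $d=z-x$. We call $m$ a {\em record time} if $d_{m-i}\le\beta^{-i}d_m$ for all $i\ge0$. Since $t^{20}\le d_j\le1$, the record times are unbounded in both directions. For a sequence $y$ between $x$ and $z$, let $\lambda_j=(y_j-x_j)/d_j$ be its relative position. The next lemma is the one-sided distortion estimate.

\begin{lem}\label{lem:conc}
Let $\Lambda$ have the properties of Lemma~\ref{lem:apriori} and satisfy {\bf A} and {\bf B}. There are $\varepsilon_0,c_0,C_0>0$ such that the following holds for any consecutive record times $m<n$ with $h=d_m\le\varepsilon_0$.

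1$)$ Let $N\ge C_0\log(1/h)$ and $\delta\ge0$. If $x\le y\le z$ on $[m-N,n]$ and $E(y)_j=\omega+\delta$ for $m-N<j<n$, then
$$
\lambda_n-\lambda_m\ge c_0\,\delta/h-C_0h .
$$

2$)$ If $u$ is continuous, then $n-m\le C_0$.
\end{lem}

These two lemmas are proved in Sections~\ref{sec:typ} and~\ref{sec:conc}.

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $\omega=\omega_-(\alpha)$, where $\alpha$ is irrational and Lemmas~\ref{lem:apriori}--\ref{lem:conc} apply. We first show that $u$ is continuous.

Suppose that $u$ has a jump. Decrease $\varepsilon_0$ so that $C_0\varepsilon_0\le1/4$ and some jump is at least $\varepsilon_0/2$. {\em Mark} the phases at which the jump is at least $\varepsilon_0/2$. There are finitely many of them modulo $1$. If $t$ is small and $[\varphi,\varphi+t]$ contains no marked phase, then $u(\varphi+t+0)-u(\varphi)\le\varepsilon_0$.

\medskip
{\em Step 1: $u'=0$ almost everywhere.} Suppose the contrary. By (\ref{eq:ratio}), the Poincar\'e recurrence theorem, the weak-type maximal inequality and the Borel--Cantelli lemma, there is $\theta$ with the following properties:
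\begin{itemize}
\item all the derivatives $u'(\theta+j\alpha)$ exist and are positive, and they do not tend to zero as $j\to+\infty$;
\item $u(\theta+j\alpha+t+0)-u(\theta+j\alpha)\le C(1+j^2)t$ for all $j$ and all $t>0$.
\end{itemize}
For a small $t_0$, let $l\ge0$ be the first time at which $[\theta+l\alpha,\theta+l\alpha+t_0]$ contains a marked phase, say $\theta+l\alpha+t$. As $t_0\to0$, we have $0<t\to0$ and $l\to\infty$. Consider the orbits
$$
x_j=u(\theta+j\alpha),\quad y_j=u(\theta+t+j\alpha),\quad z_j=u(\theta+t+j\alpha+0).
$$
Then $d_j\le\varepsilon_0$ for $0\le j<l$.

For fixed $j$ we have $\lambda_j\to1$ and $d_j/t\to u'(\theta+j\alpha)$. Also $\sup_{j<0}\beta^{-j}d_j\le Ct$. Hence there is a record time in an interval $[0,j_*]$ that does not depend on $t_0$, and at that time $\lambda\ge3/4$.

For fixed $i\ge1$, the difference $z_{l-i}-y_{l-i}$ is the jump of $u$ at the $i$-th preimage of a marked phase, so it takes finitely many positive values. On the other hand $y_{l-i}-x_{l-i}\to0$ by left continuity. Hence $\lambda_{l-i}\to0$. The jumps along one orbit have sum at most $1$, so we can fix $i_0\ge1$ with $\sum_{i\ge i_0}(z_{l-i}-y_{l-i})\le1/(16C_0)$. Let $n$ be the last record time not exceeding $l-i_0$. Since $d\le1$ and $d_{l-i_0}$ is bounded below, $l-n$ is bounded. Therefore $\lambda_n\to0$.

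Let $m<n$ be the last record time before $n$ with $\lambda_m\ge3/4$. At each record time $j\in(m,n)$ we have $d_j\le4(z_j-y_j)$. Summing Lemma~\ref{lem:conc}(1) with $\delta=0$, we get $\lambda_n\ge\frac34-C_0\varepsilon_0-\frac14\ge\frac14$, a contradiction.

\medskip
{\em Step 2: the conclusion of Step 1 contradicts Lemma~\ref{lem:apriori}(1).} Let $p/q>\alpha$ be a convergent with large $q$, and let $t=p-q\alpha$. Put $x_j=u(\theta+j\alpha)$ and $z_j=u(\theta+t+j\alpha)$. By Step 1, $d_j/t\to0$ in measure as $q\to\infty$. So we can choose $\theta$, and numbers $\eta=\eta(q)\to0$, such that $d_j\le\eta t$ for all but $\eta q$ of the times $j\in[0,q)$.

The segments $[\theta+j\alpha,\theta+j\alpha+t]$, $0\le j<q$, are disjoint modulo $1$. Hence $\sum_{0\le j<q}d_j\le1$, and each marked phase is covered at most once. Thus there is an interval $[n_1,n_2]\subset[1,q-1]$ of length at least $cq$ on which $d_j\le\varepsilon_0$.

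Put $\delta=\sqrt\eta\,t/q$. Starting from $y=z$, iterate the map $y\mapsto\max(x,\Psi_{\omega+\delta}(y))$ at the times $n_1<j<n_2$, keeping $y=z$ at $n_1$ and $n_2$. The iterates decrease to a sequence $y$ with $x\le y\le z$. For $n_1<j<n_2$ it satisfies $E(y)_j\le\omega+\delta$, with equality wherever $y_j>x_j$.

Suppose that $y>x$ throughout. The quantity $\max_{i\le j}\beta^{-i}d_i$ lies between $\beta^{-j}t^{20}$ and $\beta^{-j}$. It grows only at record times, each time by a factor of at most $K/\beta$. As $\log(1/t)=O(\log q)$, the second half of $[n_1,n_2]$ contains at least $cq$ record times, and Lemma~\ref{lem:conc}(1) applies to each consecutive pair of them. At all but $\eta q$ of these times $d_j\le\eta t$. Summation gives
$$
1\ge c\,q\,\frac{\delta}{\eta t}-C_0=\frac c{\sqrt\eta}-C_0,
$$
which is false for large $q$.

So $y_i=x_i$ for some $i\in(n_1,n_2)$. The sequence that follows $x$ up to time $i$, then $y$ up to time $n_2$, and then $z$, is a subsolution for $\omega+\delta$. By Lemmas~\ref{lem:loops}(2) and~\ref{lem:apriori}(1), $t/q\le C\delta=C\sqrt\eta\,t/q$. This is again false for large $q$. Hence $u$ is continuous.

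\medskip
{\em Step 3: smoothness.} Now $\Lambda$ is an invariant graph on which $u$ conjugates $f_\omega$ to the rotation by $\alpha$. For any two close orbits of $\Lambda$ we have $d_j\le\varepsilon_0$ for all $j$. By Lemma~\ref{lem:conc}(2) and (\ref{eq:ratio}), $d_{-i}\le C\beta^{-i}d_0$ for all $i\ge0$.

Let both orbits tend to $z\in\Lambda$. Every limit of $d/d_0$ is a solution $\xi$ of the linearized equation along $z$ with $\xi_0=1$ and $0<\xi_{-i}\le C\beta^{-i}$. The Wronskian of two such solutions at time $-i$ equals $b^{-i}$ times its value at time $0$, and it is $O(\beta^{-2i})$. Since $b<\beta^2$, it vanishes. So the limit is unique, and the graph is of class $C^1$.

A $C^1$ circle diffeomorphism with an irrational rotation number has derivatives $e^{o(n)}$ after $n$ iterations, uniformly. The normal derivative is therefore $b^ne^{o(n)}$. Thus the curve is attracting and $r$-normally hyperbolic, and hence of class $C^r$ \cite{HPS}.

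\medskip
Together with the symmetric statement for $\omega_+$, this proves 1). By Theorem~\ref{thm:diag}, if $\alpha$ is an irrational boundary point of $R(\omega)$, then $\omega$ is an end point of $T_\alpha$. This gives 2). Statement 3) follows from 2), because the level sets of $\rho_\pm$ are intervals. Finally, if $\phi$ is the lifted circle diffeomorphism induced on a quasi-periodic attractor, then $\phi+b\phi^{-1}=G+\omega$. So $G'=1+b+g'>0$ everywhere, and no such attractor exists when $\min g'\le-1-b$.

This proves Theorem~\ref{thm:main}, up to Lemmas~\ref{lem:typ} and~\ref{lem:conc}.

\section{Proof of Lemma~\ref{lem:typ}}\label{sec:typ}

Fix $g_0$, $\omega$ and a rational $\delta\in(0,|\log b|)$, and let $g=g_0+\tilde g$. Put $J'=\lfloor\delta J/|\log b|\rfloor$ and $L=\lceil C_2\log J\rceil$, where $C_2$ is chosen below. We show that the initial points of orbits with degenerate behaviour have a very small area, whereas a single degenerate orbit in $\Lambda$ would produce a larger one.

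Consider the orbit $x$ that starts at time $-J-J'$ from a point of the annulus $\T\times[-J,J]$. Let $Z_J$ be the set of initial points for which the points $x_j$, $-J-J'\le j\le3J$, are at mutual distances at least $J^{-62}$ in $\T$, and one of the following holds.
\begin{itemize}
\item[(a)] There are disjoint intervals $I,I'\subset W$ and a residue class $S$ modulo $L$ such that $|D(I)D(I')|\le4e^{-2\delta J}$ and $|\Pi|\ge e^{-\delta J/20}$. Here $\Pi$ is the product of the determinants of the components of $I\setminus S$ and of $I'\setminus S$.
\item[(b)] $D[-J,-1]\,D[1,3J]\ne0$ and $|\Delta|,|M|\le2e^{-\delta J}$.
\end{itemize}

{\em The set $Z_J$ is small.} Fix an initial point and reveal the values $g(x_j)$ one after another. Each $x_j$ is a function of the values revealed before it. Hence the conditional law of $g$ is the same Gaussian law as if the points had been fixed in advance.

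The conditional standard deviation of a linear functional, given finitely many others, is its supremum over the functions of unit Cameron--Martin norm that the others annihilate \cite{Bo}. For (\ref{eq:random}) this norm is equivalent to the Sobolev norm of order $r+2$. Use bump functions of width $J^{-62}$ with a prescribed $2$-jet at $x_j$. On the event that the points are separated, we find that each of $g'(x_j)$ and $g''(x_j)$ has conditional standard deviation at least $J^{-C_1}$, given all the other values of $g,g',g''$ at the points of the orbit. The constant $C_1$ depends only on $r$.

In case (b), $\chi$ does not depend on $g'(x_0)$ or $g''(x_0)$. We have $\Delta=g'(x_0)+\ldots$ and $M=g''(x_0)+\ldots$, where the dots involve only the other values. So the probability of (b) is at most $CJ^{2C_1}e^{-2\delta J}$.

In case (a), fix $I,I',S$, and condition also on the $g'(x_j)$ with $j\notin S$. The product $D(I)D(I')$ is affine in each of the variables $a_j$, $j\in S\cap(I\cup I')$. There are at most $4J/L+2$ of them, and the coefficient of their product is $\Pi$. A Gaussian variable $X$ with standard deviation at least $s$ satisfies ${\bf E}|AX+B|^{-3/4}\le C(s|A|)^{-3/4}$. Integrating one variable at a time, we get, for large $J$,
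$$
{\bf E}\,|D(I)D(I')|^{-3/4}\le|\Pi|^{-3/4}J^{C_1(4J/L+2)} .
$$
Take $C_2=100C_1/\delta$. Then the last factor is at most $J^{2C_1}e^{\delta J/25}$. Apply Markov's inequality and sum over the polynomially many triples $I,I',S$. We conclude that a given point belongs to $Z_J$ with probability at most $e^{-1.4\delta J}$ for large $J$.

Thus the expected area of $Z_J$ is at most $2Je^{-1.4\delta J}$. By the Borel--Cantelli lemma, almost surely
\begin{equation}\label{eq:area}
{\rm area}\,Z_J<e^{-1.3\delta J}\qquad\mbox{for all large }J.
\end{equation}
By Fubini's theorem, for almost every $\tilde g$ this holds for almost every $\omega$ and all rational $\delta$ simultaneously.

\medskip
{\em Most blocks along $\Lambda$ are not degenerate.} Let $\Lambda$ have the properties of Lemma~\ref{lem:apriori}. Let $F(\theta)$ be the determinant $D[1,L-1]$ along the orbit with phase $\theta$, and write $\log^-F=\max(0,-\log F)$. We claim that
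\begin{equation}\label{eq:blocks}
\sum_{j\in W}\log^-F(\theta+j\alpha)=o(JL)\qquad\mbox{uniformly in }\theta .
\end{equation}
By Lemma~\ref{lem:apriori}(4), $F\le e^{o(L)}$ and $\int\log^-F\,d\theta=o(L)$. By (\ref{eq:tele}) and the monotonicity of $u$, the total variation of $F$ is at most $e^{o(L)}$.

Fix $0<\eta<1/(4C_2)$ and put $\Phi=\min(1,\max(0,2-e^{\eta L}F))$. Then $\int\Phi\,d\theta=o(1)$, and the variation of $\Phi$ is at most $J^{\eta C_2+o(1)}$. By Lemma~\ref{lem:apriori}(2), the points $\theta+j\alpha$, $j\in W$, have discrepancy $O(J^{-1/4})$. Koksma's inequality bounds the error of an average by the variation times the discrepancy (for both facts see \cite[Chapter 2]{KN}). So the average of $\Phi$ over these points is $o(1)$. Since $F\ge(b/K)^L$, we have $\log^-F\le\eta L+CL\Phi$. As $\eta$ is arbitrarily small, (\ref{eq:blocks}) follows. By continuity it holds for the orbits $u(\theta+j\alpha+0)$ as well.

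Consequently, for every $z\in\Lambda$ there is a residue class $S$ whose share of the sum (\ref{eq:blocks}) is $o(J)$. For this $S$ and any disjoint $I,I'\subset W$ we have $\Pi\ge e^{-o(J)}$, since the at most four incomplete blocks contribute only $e^{-O(L)}$.

\medskip
{\em Conclusion.} Suppose that $z\in\Lambda$ violates {\bf A} or {\bf B} for this $\delta$ and a large $J$. Consider the disc of radius $e^{-1.1\delta J}$ about its point at time $-J$. By Lemma~\ref{lem:apriori}(4), orbits through this disc stay within $e^{-1.1\delta J+o(J)}$ of $z$ on $W$, and within $e^{-0.1\delta J+o(J)}$ of $z$ back to time $-J-J'$. By Lemma~\ref{lem:apriori}(2),(3), the points $z_j$ in this range are $J^{-61}$-separated in $\T$. So these orbits satisfy the separation condition.

By (\ref{eq:tele}), their determinants on subintervals of $W$ differ from those of $z$ by at most $e^{-1.1\delta J+o(J)}$. If $z$ violates {\bf A}, they satisfy (a), because each factor of $\Pi$ for $z$ is at least $(b/K)^L$. If $z$ violates {\bf B}, their values of $\Delta$ and $M$ differ from those of $z$ by at most $e^{-1.1\delta J+0.04\delta J+o(J)}$, so they satisfy (b).

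Hence $Z_J$ contains the preimage of the disc under $f_\omega^{J'}$. Its area is at least $cb^{-J'}e^{-2.2\delta J}\ge ce^{-1.2\delta J}$, contrary to (\ref{eq:area}). This proves {\bf A} and {\bf B} for small rational $\delta$. The same argument applies to an arbitrary small $\delta$ if we define $Z_J$ with a rational $\delta'\in(0.999\delta,\delta)$. Lemma~\ref{lem:typ} is proved.

\section{Proof of Lemma~\ref{lem:conc}}\label{sec:conc}

Let $m=0$, and put $\xi_j=d_j/h$. By the definition of record times,
\begin{equation}\label{eq:rec}
\xi_{-j}\le\beta^{-j}\ \ (j\ge0),\qquad \xi_j<\beta^j\ \ (0<j<n),\qquad \xi_n\ge\beta^n .
\end{equation}
Let $\gamma_j$ be the second divided difference of $G$ at $x_j,y_j,z_j$. It equals $\frac12G''$ at a point of $[x_j,z_j]$. Put
$$
\nu_j=\lambda_j(1-\lambda_j),\qquad \pi_j=b^{-j}\xi_j\xi_{j+1},\qquad Q_j=\pi_j(\lambda_{j+1}-\lambda_j).
$$
Since $x$ and $z$ are orbits, the equation $E(y)_j=\omega+\delta$ reads
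$$
d_{j+1}(\lambda_{j+1}-\lambda_j)-bd_{j-1}(\lambda_j-\lambda_{j-1})=\delta-\gamma_j\nu_jd_j^2 .
$$
Multiply by $b^{-j}d_j/h^2$ and sum. If $C_0$ is large, then $|Q_{-N}|\le C(b/\beta^2)^N\le h^3$. Therefore
\begin{equation}\label{eq:Q}
Q_j=\frac\delta h\sum_{-N<i\le j}b^{-i}\xi_i-h\sum_{-N<i\le j}b^{-i}\gamma_i\nu_i\xi_i^3+O(h^3).
\end{equation}
By (\ref{eq:rec}), the parts of these sums with $i\le0$ are dominated by geometric series.

Put $\sigma=\max(h,\beta^n)$. Let $\sigma_0$ be small enough for the argument below, and take $\varepsilon_0<\sigma_0$. If $\sigma\ge\sigma_0$, then $n$ is bounded, and $\pi_j$ is bounded above and below for $0\le j<n$. In this case (\ref{eq:Q}) gives $Q_j\ge\delta/h-Ch$, and both statements of the lemma follow.

It remains to consider $\sigma\to0$. We write $X\lesssim Y$ if $X\le\sigma^{-o(1)}Y$, uniformly over all the orbits considered. We write $X\approx Y$ if $X\lesssim Y\lesssim X$, and $O^*(Y)$ for a quantity whose modulus is $\lesssim Y$. Put
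$$
k=\lfloor\log\sigma/\log b\rfloor,\qquad J=4k .
$$
Then $b^k\approx\sigma$ and $n\ge10k$. Note that powers of $J$ are $\approx1$. The quantities $D,\chi,\Delta,M$ refer to the upper orbit $z$.

\medskip
{\em The two halves of $W$.} By (\ref{eq:rec}), $d_j\lesssim\sigma^{-2/5}h\lesssim\sigma^{3/5}$ for $-J-1\le j\le0$. By Lemma~\ref{lem:apriori}(4), $d_j\lesssim h$ for $0\le j\le3J+1$.

Fix a small $\varepsilon>0$ and put $\ell=\lfloor\varepsilon J\rfloor$. Apply (\ref{eq:dir}) to $d$ on $[-\ell,\ell]$ at $j=0$. By (\ref{eq:rec}) it gives $\tilde D[-\ell,\ell]\lesssim\beta^\ell+(b/\beta)^\ell$. By (\ref{eq:tele}), $D[-\ell,\ell]\lesssim\beta^\ell+\sigma^{3/5}$, which is exponentially small in $J$. So condition {\bf A} gives $D(I)\approx1$ for all intervals $I\subset W$ disjoint from $[-\ell,\ell]$. Adding $\ell$ sites changes $D$ by a factor $e^{O(\varepsilon J)}$, and $\varepsilon$ is arbitrary. Hence
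\begin{equation}\label{eq:halves}
D(I)\approx1\qquad\mbox{for all intervals }I\subset W\setminus\{0\}.
\end{equation}
In particular, the weights $w_j=b^{-j}\chi_j$ satisfy $w_j\approx1$ for $j\ge0$ and $w_j\approx b^{|j|}$ for $j\le0$, and $|M|\lesssim1$.

Let $z+v$ be any sequence on $[-J-1,3J+1]$ with $|v_j|\lesssim\sigma^{3/5}$ whose defect vanishes on $W\setminus\{0\}$. There $v$ solves an equation (\ref{eq:lin}) with $\tilde a_j=a_j+O^*(\sigma^{3/5})$. By (\ref{eq:tele}), (\ref{eq:dir}) and (\ref{eq:halves}),
\begin{equation}\label{eq:profile}
\begin{array}{ll}
v_j=\chi_jv_0\,(1+O^*(\sigma^{3/5}))+\tau_jv_{3J+1},\quad \tau_j\approx1, &\quad 0<j\le3J,\\[3pt]
v_j=\chi_jv_0\,(1+O^*(\sigma^{3/5}))+O^*(b^{J+j}|v_{-J-1}|), &\quad -J\le j<0 .
\end{array}
\end{equation}
Suppose in addition that $|v_0|\le\sigma^{3/4}$, $|v_{3J+1}|\lesssim\sigma|v_0|$ and $|v_{-J-1}|\lesssim\sigma^{-2/5}|v_0|$. The defect of $z+v$ is
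$$
e_j=v_{j+1}+bv_{j-1}-a_jv_j-\tfrac12G''(z_j)v_j^2+O(|v_j|^3).
$$
Multiply by $w_j$ and sum over $W$. The linear terms cancel except at $0$ and at the ends. In the nonlinear terms substitute (\ref{eq:profile}). We obtain
\begin{equation}\label{eq:fold}
e_0=w_{3J}v_{3J+1}+bw_{-J}v_{-J-1}-\Delta v_0-\tfrac12Mv_0^2+O^*(\sigma^{1/2}v_0^2).
\end{equation}

\medskip
{\em The tangency is quadratic.} Take $v=-d$, and put $\xi_*=\xi_{3J+1}$. By (\ref{eq:profile}), $\xi_j\approx b^j+\xi_*$ for $0\le j\le3J+1$. If $n>3J+1$, then $\xi_*<\beta^{3J+1}\approx\sigma^{6/5}$. If $n\le3J+1$, then $\xi_n\approx\beta^n$ by (\ref{eq:ratio}) and (\ref{eq:rec}), while $b^n\le\sigma^9\beta^n$. So in this case $\xi_*\approx\beta^n$. In both cases $\xi_*\lesssim\sigma$, and (\ref{eq:fold}) applies with $e_0=0$:
\begin{equation}\label{eq:depth}
w_{3J}\,\xi_*=\Delta-\tfrac12Mh+O^*(\sigma^{1/2}h+\sigma^3).
\end{equation}
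Hence $\Delta\lesssim\sigma$. By condition {\bf B} and (\ref{eq:halves}), $|M|\approx1$.

\medskip
{\em The sign of the tangency.} Prescribe $v_0=\pm\sigma^{3/4}$ and $v=0$ outside $W$, and solve $E(z+v)_j=\omega$ on $W\setminus\{0\}$. On each half of $W$, the entries of the inverse of the linearized operator are ratios of determinants times non-negative powers of $b$. So they are $O^*(1)$ by (\ref{eq:halves}). The contraction principle therefore gives a solution with $|v_j|\lesssim\sigma^{3/4}$. By (\ref{eq:profile}), all $v_j$, $j\in W$, have the sign of $v_0$. So do the defects at $-J-1$ and $3J+1$. Since $\Delta|v_0|\lesssim\sigma^{1/4}v_0^2$, formula (\ref{eq:fold}) shows that $e_0$ has the sign of $-M$.

If $M>0$, the choice $v_0<0$ gives a subsolution below $z$, which Lemma~\ref{lem:min} forbids. Hence $M<0$. Then the choice $v_0>0$ gives a supersolution above $z$, and Lemma~\ref{lem:min} shows that $u$ is discontinuous. So for continuous $u$ we always have $\sigma\ge\sigma_0$, which proves 2).

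Next, $\xi_*\approx\sigma$ and $n\le3J+1$. Indeed, if $\sigma=\beta^n$, then $n<10(k+1)\le3J+1$, and so $\xi_*\approx\beta^n=\sigma$. If $\sigma=h$, then (\ref{eq:depth}) with $\Delta>0$ and $M<0$ gives $\xi_*\gtrsim\sigma$, which excludes $n>3J+1$. Together with (\ref{eq:profile}), this yields
\begin{equation}\label{eq:xi}
\xi_j\approx1\quad(-2k\le j\le0),\qquad \xi_j\approx b^j+\sigma\quad(0\le j\le n).
\end{equation}
For $-2k\le i\le k$ we have more precisely $\xi_i=\chi_i(1+O^*(\sigma^{3/5}))+O^*(\sigma)$ and $\gamma_i=\frac12G''(z_i)+O^*(\sigma)$. The terms of $M$ with $i>k/2$ or $i<-2k$ have sum $O^*(\sigma)$. Therefore
\begin{equation}\label{eq:sumM}
\sum_{i=-2k}^{j}b^{-i}\gamma_i\xi_i^3=\tfrac12M+O^*(\sigma^{1/2})\qquad(k/2\le j\le k).
\end{equation}

\medskip
{\em The estimate of $\lambda_n-\lambda_0$.} For large $C_0$ we have $N>2k$. By (\ref{eq:rec}), the terms with $i<-2k$ in the second sum of (\ref{eq:Q}) add up to $O((b/\beta^3)^{2k})=O(\sigma^{7/5})$. By (\ref{eq:xi}), the terms with $k<i\le j$ add up to $O^*(b^{-j}\sigma^3)$. In the remaining terms we replace $\nu_i$ by $\nu_0$. Since $|\nu_i-\nu_0|\le|\lambda_i-\lambda_0|$, the error is $O(V)$, where
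$$
V=\sum_{i=-2k}^kb^{-i}\xi_i^3\,|\lambda_i-\lambda_0| .
$$
On $[-2k,k]$ we have $\pi_j\approx b^{|j|}$ and $b^{-i}\xi_i^3\lesssim b^{|i|}$. Hence, by (\ref{eq:Q}),
$$
V\lesssim\max_{-2k\le j\le k}|Q_j|\lesssim\delta/h+h(\nu_0+V+\sigma^{7/5}).
$$
As $h\le\sigma$, it follows that $V\lesssim\delta/h+h\nu_0+h\sigma^{7/5}$. For $j\ge0$ the first sum in (\ref{eq:Q}) is at least $1$. Using (\ref{eq:sumM}) and $M<0$, we obtain
$$
\begin{array}{ll}
Q_j\ge\dfrac{\delta}{2h}-O^*(h\nu_0+h\sigma^{7/5}), &\quad 0\le j<k/2,\\[10pt]
Q_j\ge\dfrac{\delta}{2h}+\dfrac{h\nu_0|M|}4-O^*(h\sigma^{7/5}+hb^{-j}\sigma^3), &\quad k/2\le j<n .
\end{array}
$$
By (\ref{eq:xi}), $\pi_j\approx b^{-j}(b^j+\sigma)^2$ for $0\le j<n$. Thus $\pi_j\gtrsim\max(\sigma,b^{-j}\sigma^2)$ for all these $j$, while $\pi_j\gtrsim\sigma^{1/2}$ for $j<k/2$, and $\pi_k\approx\sigma$. Divide by $\pi_j$ and sum over the $n=O(J)$ values of $j$:
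$$
\lambda_n-\lambda_0\ge\frac{\delta}{2h\pi_0}+h\nu_0\left(\frac{|M|}{4\pi_k}-O^*(\sigma^{-1/2})\right)-O^*(h\sigma^{2/5}).
$$
The bracket is positive, since $|M|/\pi_k\approx\sigma^{-1}$. Also $\pi_0=\xi_1\le K$. Hence $\lambda_n-\lambda_0\ge\delta/(2Kh)-h$ for small $\sigma$. Lemma~\ref{lem:conc} is proved.

\end{document}
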